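\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{{\rm i}}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{\bf Full measure sets of smooth solutions\\
with polynomially growing Sobolev norms\\
for the hyperbolic NLS equation}
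\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the hyperbolic nonlinear Schr\"odinger equation on a rectangular two-dimensional torus,
with or without a convolution potential. For a residual set of aspect ratios, of Hausdorff dimension one,
we prove that almost every smooth initial datum gives rise to a solution whose Sobolev norms either blow up
or grow at least like a power of time, along a sequence of times.
For the cubic equation this holds for every $H^s$ norm with $s>1/2$.
For saturable nonlinearities all solutions are global, and polynomial growth has probability one.
The data may be Gaussian or uniformly distributed, arbitrarily small, and of class $C^\infty$ or even Gevrey.
The proof combines the nonlinear Plancherel identity with an estimate of the amount of information
needed to describe a slowly growing solution.
\end{abstract}

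\tableofcontents

\section{Introduction}

There are two competing pictures of the long time behaviour of a Hamiltonian PDE on a compact domain.
According to KAM theory, most small solutions of a close-to-integrable equation should lie on invariant tori,
and keep their size and regularity forever. According to the theory of weak turbulence,
a typical solution should develop finer and finer scales, so that its Sobolev norms grow.
Special solutions of either kind do not decide between the two pictures.
One has to fix a measure on the initial data and follow a set of positive measure for all times.

Biasco, Corsi, Gentile and Procesi \cite{BCGP} did this on the KAM side. For the quintic nonlinear Schr\"odinger (NLS)
equation on the circle and for most convolution potentials, they proved that the small Gevrey data
generating almost-periodic solutions have asymptotically full measure.
They suggest that such behaviour should be the rule for close-to-integrable PDEs,
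and that diffusive solutions should be sought below Gevrey regularity.

In this paper we ask the same question, with the same kind of nonlinearities, potentials and measures,
for the hyperbolic NLS equation. We find that there the turbulent picture is the right one,
with probability one and with a polynomial rate.

\subsection{Main results}

The model case is the equation for the envelope of a train of deep water waves \cite{Zak},
\begin{equation}\label{cubic}
\ii u_t+u_{x_1x_1}-\al^2u_{x_2x_2}=\varepsilon|u|^2u,\qquad x\in\T^2 ,
\end{equation}
where $\al>0$ is the aspect ratio of the periodic box. For $\varepsilon=0$ every solution is almost-periodic.
For any $\varepsilon\ne0$ we prove the following; precise statements are in Section \ref{setup}.
\begin{quote}\it
For a generic aspect ratio and every $s>1/2$ there is $\delta>0$ such that, for almost every smooth initial datum,
$(1+t)^{-\delta}\|u(t)\|_{H^s}$ is unbounded on the interval of existence of the solution.
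\end{quote}
Here ``generic'' refers to Baire category, while ``almost every'' refers to any measure in a large class
of product measures. The result extends to all odd powers, to saturable nonlinearities,
and to every convolution potential whose Fourier coefficients are real and $O(|k|^{-1})$. It is also quantitative.
\begin{quote}\it
There are arbitrarily large times $T$ such that, discarding data of very small mass,
the probability that the $H^s$ norm stays below $T^{2\delta}$ up to time $T$ is at most $e^{-T}$.
\end{quote}

\subsection{Context and background}

Full dimensional invariant tori for the NLS equation on the circle with a convolution potential go back to Bourgain \cite{B05},
and their measure was estimated in \cite{BCGP}. Without external parameters, infinite dimensional tori
were constructed by Bernier, Gr\'ebert and Robert \cite{BGR}, and full dimensional ones by Bernier and Procesi \cite{BP}.
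Tong and Li \cite{TL} built a potential for which no solution stays in a certain tube around a torus with polynomially decaying actions.

Bourgain \cite{B00} asked whether the Sobolev norms of a solution of a periodic NLS equation can be unbounded,
and how fast they can grow. For the elliptic cubic equation on $\T^2$, growth by an arbitrarily large factor was obtained
in \cite{CKSTT,GK}, and infinite cascades were recently constructed by Chen \cite{Chen}.
Unbounded orbits had been found before for modified nonlinearities \cite{Hani} and on $\R\times\T^2$ \cite{HPTV}.
These works construct special solutions. For the integrable Szeg\H o equation, G\'erard and Grellier \cite{GG}
proved superpolynomial growth for a residual set of smooth data; a residual set, however, may have measure zero.
We know of no earlier power-like lower bound that holds on a set of positive measure of smooth data
for an autonomous NLS equation on a torus.

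For the hyperbolic equation we refer to the survey \cite{SW}. On the square torus the cubic equation is locally well-posed
in $H^s$ for $s>1/2$, and this threshold is sharp \cite{GT,Wang}; see also \cite{ShW}.
It is classical that the Benjamin--Feir instability region of a plane wave is unbounded in frequency space, and Martin and Yuen \cite{MY}
observed numerically that it makes energy leak to high modes. This is the mechanism that we use.

\subsection{Outline of the paper}

Let $Q(k)=k_1^2-\al^2k_2^2$. In the equation for the difference of two solutions of \eqref{cubic},
the $a$-th Fourier coefficient of $u^2$ couples the modes $k$ and $a-k$. When $k$ is large and close to the null cone of $Q$,
these two modes approximately solve a $2\times2$ Dirac system with spectral parameter $\la=Q(k)+Q(a-k)$.
The coefficient of this system is unknown, since we know nothing about $u$.
Still, the nonlinear Plancherel identity and the conservation of mass force the system to expand exponentially, on average over $\la$.
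For our aspect ratios the available values of $\la$ form a very fine net, so many pairs of modes expand.

The main difficulty comes from the smoothness of the data. The random part of the $k$-th mode may be as small as $e^{-|k|^\theta}$,
and it becomes visible only after a time polynomial in $|k|$. Long before that, the low modes, which may be chaotic,
have amplified its feedback, and the Dirac system has changed completely. So it is not enough to perturb one solution.

Instead we divide all the slowly growing solutions into cells. Two solutions in the same cell agree roughly in all the modes,
and with exponential accuracy in the few modes that we cannot analyse. Inside a cell the expansion can be followed up to the final time,
and it forces the cell to have very small measure. The number of cells is too small to compensate for this.

Section \ref{apriori} contains the a priori bounds, Section \ref{modes} the arithmetic of the resonant modes,
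and Section \ref{dirac} the estimates on Dirac systems. The main theorem is proved in Sections \ref{part1} and \ref{part2},
and the remaining statements in Section \ref{last}.

\subsection{Methods and tools}

The nonlinear Plancherel identity is the trace formula of Zakharov--Shabat scattering theory \cite{FT,TT};
we reprove it because we need a localised form. The almost additivity estimate of Section \ref{dirac} adapts the usual proof
of Kolmogorov's theorem on holomorphic functions with positive real part. That a set must be null when expansion exceeds entropy
is the principle behind the escape rate formula of Bowen and Ruelle \cite{BR}.
Recording finitely many modes in order to control the others is an idea of Foias and Prodi \cite{FP}.
We use both ideas in a setting with no dissipation, no uniform hyperbolicity and no invariant measure.
The only dispersive input is the Strichartz estimate of Burq, G\'erard and Tzvetkov \cite{BGT}.

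\subsection{Conclusions}

For a standard Hamiltonian PDE with a local nonlinearity, arbitrarily close to a linear integrable one,
power-like growth can be the typical behaviour, and neither smallness nor Gevrey regularity of the data prevents it.

The result has the following limits. The proof uses that $Q$ is indefinite, and says nothing about the elliptic equation.
Our aspect ratios form a set of Lebesgue measure zero, and we do not know what happens for almost every $\al$.
For pure powers we do not exclude blow-up in finite time. The exponents that we obtain are small, and we have not tried to optimise them.

\section{Set up and main results}\label{setup}

We give $\T^2=(\R/2\pi\Z)^2$ the normalised Lebesgue measure, and write $u=\sum_k u_ke^{\ii k\cdot x}$ and
$\|u\|_s^2=\sum_k\langle k\rangle^{2s}|u_k|^2$, with $\langle k\rangle=\max\{1,|k|\}$. Consider the Cauchy problem
\begin{equation}\label{nls}
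\ii u_t+u_{x_1x_1}-\al^2u_{x_2x_2}=\mathcal V*u+F(u),\qquad u(0)=W .
\end{equation}
Here $(\mathcal V*u)_k=V_ku_k$, with $V_k\in\R$ and $\sup_k\langle k\rangle|V_k|<\infty$; the case $\mathcal V=0$ is allowed.
The nonlinearity is $F(z)=f(|z|^2)z$, with $f$ real and smooth. We set
\[
\sA=\partial_zF=f(|z|^2)+|z|^2f'(|z|^2),\qquad \sB=\partial_{\bar z}F=z^2f'(|z|^2),
\]
so that $\sA$ is real, and we assume that for some integers $n,r\ge1$ and some $C>0$
\begin{equation}\label{hyp}
|D^2F(z)|\le C(1+|z|)^{2n-1},\qquad |\sB(z)|\ge C^{-1}\min\{|z|,|z|^{-1}\}^r .
\end{equation}
For $\varepsilon\ne0$ this covers the powers $F=\varepsilon|z|^{2n}z$ and, with $n=1$,
the saturable nonlinearity $F=\varepsilon|z|^2z/(1+|z|^2)$. We put $s_n=1-1/(2n)$.

Since $H^2$ is an algebra, each $W\in H^2$ gives a unique maximal solution $u\in C([0,T_*),H^2)$.
It depends continuously on $W$ and it conserves $\|u\|_0$.

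\subsection{Aspect ratios and measures}

\begin{defi}\label{adm}
Let $\al=[d_0;d_1,d_2,\dots]>0$ be irrational, with convergents $p_j/q_j$. We call $\al$ \emph{admissible}
if there is $\tau\ge1$ such that, for infinitely many odd integers $N$, there is an index $l$ with
\[
N\le q_l\le N^\tau,\qquad d_{l+1}=\dots=d_{l+6}=N,\qquad d_j\le\log N\ \text{ for all other }1\le j\le N .
\]
\end{defi}

\begin{prop}\label{size}
The admissible numbers form a residual subset of $(0,\infty)$ of Hausdorff dimension one.
\end{prop}

Given $\theta>0$, we say that a probability measure $\mu$ on $H^2$ is \emph{of class $\theta$} if the Fourier coefficients $W_k$
are independent and, for some $C$, each $W_k$ has a density on $\C$ bounded by $Ce^{|k|^\theta}$.

\begin{rmk}
The main examples are the laws of $W^0+\sum_k\rho_kg_ke^{\ii k\cdot x}$, where $W^0$ is a fixed smooth function and the $g_k$
are independent, and either standard Gaussian or uniform in the unit disc. The weights $\rho_k=\rho\langle k\rangle^{-p}$ with $p>3$,
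and $\rho_k=\rho\,e^{-\log^2\langle k\rangle}$, give measures of class $\theta$ for every $\theta$; the latter give $C^\infty$ data.
The Gevrey weights $\rho_k=\rho\,e^{-|k|^{\theta'}}$, which are the ones used in \cite{BCGP},
give measures of class $\theta$ when $\theta'<\theta$. The amplitude $\rho>0$ is arbitrary.
\end{rmk}

\subsection{Polynomial growth for a full measure set of initial data}

\begin{theorem}\label{main}
Let $\al$ be admissible and let $s>s_n$. There exist $\delta=\delta(s,n,r)>0$ and $\theta=\theta(s,n,r,\tau)>0$
such that, for every measure $\mu$ of class $\theta$, the solution of \eqref{nls} satisfies
\begin{equation}\label{growth}
\limsup_{t\to T_*}\frac{\|u(t)\|_s}{(1+t)^\delta}=\infty
\end{equation}
for $\mu$-almost every $W$. More precisely, there is a sequence of times $T\to\infty$, independent of $\mu$ and $\mathcal V$,
along which eventually
\begin{equation}\label{quant}
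\mu\Big\{W:\ T_*>T,\quad \|W\|_0\ge T^{-2\delta},\quad \sup_{0\le t\le T}\|u(t)\|_s\le T^{2\delta}\Big\}\le e^{-T}.
\end{equation}
\end{theorem}

\begin{rmk}
For the saturable nonlinearity $DF$ and $D^2F$ are bounded. Hence $\|F(u)\|_1\le C\|u\|_1$ and, since
$\|\nabla u\|_{L^4}^2\le C\|u\|_1\|u\|_2$, also $\|F(u)\|_2\le C(1+\|u\|_1)\|u\|_2$.
By Gronwall's lemma $T_*=\infty$ for all data. So in this case \eqref{growth} is polynomial growth in infinite time, for every $s>1/2$.
\end{rmk}

\begin{rmk}
For $s\ge1$ one has $\|u\|_1\le\|u\|_0^{1-1/s}\|u\|_s^{1/s}$. Thus \eqref{growth} holds with the exponent $s\,\delta(1,n,r)$,
which is linear in $s$.
\end{rmk}

\subsection{Prevalence and statistical instability}

A subset of $C^\infty(\T^2)$ is \emph{prevalent} \cite{HSY} if its complement lies in a Borel set all of whose translates
are null for some compactly supported probability measure.

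\begin{coro}\label{prev}
Let $\al$ be admissible. There is a prevalent and residual set of data in $C^\infty(\T^2)$ on which,
for every $s>s_n$, \eqref{growth} holds with some $\delta>0$ depending only on $s,n,r$.
\end{coro}

\begin{rmk}
Almost-periodic functions are bounded. So the solutions that are almost-periodic in $H^s$, $s>s_n$, have measure zero,
and almost every solution leaves every ball of $H^s$, however small the datum.
For \eqref{nls} both the abundance of almost-periodic solutions and the Lyapunov statistical stability proved in \cite{BCGP} fail,
for every potential.
\end{rmk}

\section{A priori bounds and choice of the scales}\label{apriori}

It suffices to prove Theorem \ref{main} for $s_n<s<1$, and we fix such an $s$.
Constants $C,c>0$ may depend on $\al,\mathcal V,F,s,\mu$. Exponents written $O(1)$ depend only on $s,n,r$.
For $R\ge2$ and an integer $T\ge1$, define the Borel set
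\[
\Omega=\Big\{W\in H^2:\ T_*>T,\quad\|W\|_0\ge R^{-1},\quad\sup_{0\le t\le T}\|u(t)\|_s\le R\Big\}.
\]
We identify a datum in $\Omega$ with its solution on $[0,T]$.

\subsection{Slowly growing solutions}

We use the following Strichartz estimate: if $2<p<\infty$, $1/p+1/q=1/2$ and $s'>1/p$, then
\begin{equation}\label{str}
\|e^{-\ii tQ(D)}W\|_{L^p([0,1],L^q)}\le C\|W\|_{s'} .
\end{equation}
See \cite{BGT}, and \cite{GT,MT} for non-elliptic operators. The proof in \cite{BGT} needs only that the kernel of the propagator,
localised at frequencies up to $\nu$, be $O(|t|^{-1})$ for $|t|\le c/\nu$.
This holds for every $\al$, since the kernel is a product of two one-dimensional Schr\"odinger kernels.

\begin{lemma}\label{bounds}
There are $c_0>0$ and $\sigma\in(0,1)$, with $1/\sigma$ an integer, depending only on $s,n,r$,
such that for $R$ large, $\La=R^{c_0}$ and $u\in\Omega$ the following holds.
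\begin{enumerate}
\item The function $g_u=(1+\|u\|_{C^\sigma})^{2n}$ satisfies $\int_Ig_u\,dt\le(\La|I|)^\sigma$
for all intervals $I\subset[0,T]$ with $|I|\le1$.
\item One has $\|u(t)-u(t')\|_0\le\La|t-t'|^{1/5}$. Every Fourier coefficient $y(t)$ of $\sA(u)$ or $\sB(u)$
satisfies $|y|\le\La$ and $|y(t)-y(t')|\le\La|t-t'|^{1/5}$.
\item One has $\|\sB(u(t))\|_0\ge\La^{-1}$ for all $t$, and $\int_0^T\|\sB(u)\|_{1/2}^2\,dt\le\La^2T$.
\end{enumerate}
Moreover, any $H^2$ solution with $T_*<\infty$ is unbounded in $H^s$.
\end{lemma}

\begin{proof}
Choose $p>2n$ and $\sigma$ with $s>1-1/p+\sigma$ and $\sigma\le1-2n/p$.
By \eqref{str} and the Sobolev embedding, the linear flow maps $H^s$ into $L^p([0,1],C^\sigma)$.
Since $s<1$, the characterisation of $H^s$ by differences gives
\[
\|F(u)\|_s\le C(1+\|u\|_{L^\infty})^{2n}\|u\|_s,\qquad
\|\sB(u)\|_s\le C(1+\|u\|_{L^\infty})^{2n-1}\|u\|_s .
\]
By Duhamel's formula, $X=\|u\|_{L^p(I,C^\sigma)}$ satisfies $X\le CR(1+|I|^{1-2n/p}X^{2n})$ for $|I|\le1$.
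By continuity $X\le2CR$ on intervals of length $R^{-O(1)}$, hence $X\le R^{O(1)}$ whenever $|I|\le1$.
H\"older's inequality gives item 1. This argument uses only the bound on $\|u\|_s$.
Together with $\|F(u)\|_2\le C(1+\|u\|_{L^\infty})^{2n}\|u\|_2$ and Gronwall's lemma, it also proves the last assertion.

Since $H^s\subset L^{4n}$, the norms $\|F(u)\|_{L^1}$, $\|\sA(u)\|_0$, $\|\sB(u)\|_0$ and $\|u_t\|_{-2}$ are at most $R^{O(1)}$.
Interpolation between $H^{-2}$ and $H^{1/2}$ gives $\|u(t)-u(t')\|_0\le R^{O(1)}|t-t'|^{1/5}$.
By Cauchy--Schwarz, $\|\sA(u(t))-\sA(u(t'))\|_{L^1}\le R^{O(1)}\|u(t)-u(t')\|_0$, and likewise for $\sB$. This gives item 2.

We have $\|u\|_0\ge R^{-1}$ and $\|u\|_{L^4}\le CR$. By the Paley--Zygmund and Chebyshev inequalities,
$(2R)^{-1}\le|u|\le R^6$ on a set of measure at least $cR^{-8}$. So \eqref{hyp} gives $\|\sB(u)\|_0\ge R^{-O(1)}$.
Finally, $(2n-1)/s<2n$ implies
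$\|\sB(u)\|_{1/2}^2\le\|\sB(u)\|_0^{2-1/s}\|\sB(u)\|_s^{1/s}\le R^{O(1)}g_u$, and item 3 follows.
\end{proof}

\subsection{The scales}

From now on $N$ and $l$ are as in Definition \ref{adm}, $N$ is large, and $M=\sqrt N$. For an integer $\La$ set
\begin{equation}\label{scales}
\kappa=\La^{75},\quad T=\kappa^{12},\quad J=\La T,\quad\Gamma=J^{20},\quad
\eta=\Gamma^{-3},\quad L=\eta^{-1/\sigma},\quad K=L^{30}.
\end{equation}
We take the largest $\La$ for which $K^7\le M$, so that $\La$ is comparable to a fixed positive power of $N$.
We put $R=\La^{1/c_0}$ and define $\delta$ by $R=T^{2\delta}$. Then \eqref{quant} follows from
\begin{equation}\label{goal}
\mu(\Omega)\le e^{-M}.
\end{equation}
We also write $t_j=j/\La$ for $0\le j\le J$, and $\varrho=e^{-2J}$.

\section{The resonant modes}\label{modes}

Call \emph{special} the twelve vectors $h_*=(\pm p_j,q_j)$, $l\le j\le l+5$. Recall that
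\begin{equation}\label{cf}
(d_{j+1}+2)^{-1}<q_j|p_j-\al q_j|<d_{j+1}^{-1},
\end{equation}
and that $p_j-\al q_j$ alternates in sign. Therefore
\begin{equation}\label{special}
cM^{-2}\le|Q(h_*)|\le CM^{-2},\qquad N\le|h_*|\le CN^{\tau+5}.
\end{equation}
Since $N$ is odd, the recursion for the convergents shows that $(p_j,q_j)$, $l\le j\le l+5$, runs with period three
through the nonzero classes of $\Z^2/2\Z^2$. Hence \emph{each nonzero class contains special vectors with either sign of $Q$}.

Note the identity
\begin{equation}\label{para}
Q(k)+Q(a-k)=\tfrac12\big(Q(a)+Q(2k-a)\big).
\end{equation}
We call a mode $k$ \emph{resonant} if $|Q(2k-a)|\le K$ for some $|a|\le L$, and \emph{neutral} otherwise.
A \emph{special pair} with harmonic $a$ is a pair of modes
\begin{equation}\label{pair}
(k,k')=\Big(\frac{a+\nu h_*}2,\frac{a-\nu h_*}2\Big),\qquad
|a|\le L,\quad\nu\ge1,\quad\nu h_*\equiv a\bmod2,\quad\nu^2|Q(h_*)|\le K ,
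\end{equation}
and its two modes are called \emph{special}. The other resonant modes are called \emph{exceptional} if $|k|\le e^K$,
and \emph{far} otherwise.

\begin{lemma}\label{arith}
\begin{enumerate}
\item There are at most $K^4$ exceptional modes.
\item If $k$ is neutral, then $|Q(k)+Q(b-k)|\ge K/4$ for all $|b|\le L$.
\item The special pairs are disjoint. If $k$ belongs to one with harmonic $a$, then $N/3\le|k|\le N^{\tau+6}$ and, for $|b|\le L$,
\[
|Q(k)-Q(k-b)|\ge K/4\ \text{ if }b\ne0,\qquad|Q(k)+Q(b-k)|\ge K/4\ \text{ if }b\ne a .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We first claim that $|Q(h)|\ge1/K$ for every primitive $h$ with $|h|\le3e^K$ such that neither $h$ nor $-h$ is special.
We may assume $h_1\ge0$ and $h_2>0$, so that $|Q(h)|\ge\al h_2|h_1-\al h_2|$.
If $h_1/h_2$ is not a convergent, this is at least $\al/2$ by Legendre's theorem.
Otherwise its index is at most $CK<N$, and \eqref{cf} gives the lower bound $\al/(2+\log N)\ge1/K$.

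The reduced fractions $h_1/h_2\ge0$ with $2^i\le h_2<2^{i+1}$ and $|Q(h)|\le K$ lie within $K4^{-i}/\al$ of $\al$,
and they are $4^{-i-1}$-separated. So there are at most $CK^2$ primitive vectors with $|h|\le3e^K$ and $|Q(h)|\le K$.
By the claim, each of them which is not special up to sign has at most $2K$ nonzero multiples with $|Q|\le K$.
Thus there are at most $CL^2K^3\le K^4$ exceptional modes. Item 2 follows from \eqref{para}, since $|Q(b)|\le CL^2$.

In item 3, the bounds on $|k|$ follow from \eqref{special}. Write $2k=a+h$ and $h^\pm=h_1\pm\al h_2$.
The bilinear form of $Q$ is $Q(h,b)=\frac12(h^+b^-+h^-b^+)$.
One of the numbers $|h^\pm|$ is at least $\al N$, and the other one is at most $K/(\al N)$.
For $0<|b|\le2L$ the claim gives $|b^+b^-|\ge1/K$, hence $c/(KL)\le|b^\pm|\le CL$.
Since $N\ge K^{14}$, we obtain $|Q(h,b)|\ge2K$ for all such $b$.
The first inequality now follows from $Q(k)-Q(k-b)=Q(h,b)+O(L^2)$. For $b\ne a$ we get
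$|Q(2k-b)|=|Q(h+a-b)|\ge4K-K-CL^2>K$. This gives the second inequality, by \eqref{para}.
It also shows that $k$ determines $a$, and hence the pair.
\end{proof}

\section{A quantitative nonlinear Plancherel theorem}\label{dirac}

Let $\beta:[0,T]\to\C$ satisfy
\begin{equation}\label{beta}
|\beta|\le\La,\qquad|\beta(t)-\beta(t')|\le3\La^2|t-t'|^{1/5},
\end{equation}
and let $\|\beta\|$ be its norm in $L^2(0,T)$. Let $G(t,t')$ be the propagator, from time $t$ to time $t'$, of
\begin{equation}\label{sys}
\dot z=\begin{pmatrix}0&\beta(t)e^{\ii\la t}\\ \bar\beta(t)e^{-\ii\la t}&0\end{pmatrix}z .
\end{equation}
For $i\le j$ write $G_{ij}=G(t_i,t_j)$, and let $P_{ij}=P_{ij}(\la)$ be the upper left entry of this matrix.
For real $\la$ the propagator belongs to $SU(1,1)$, and its norm over a time at most $1/\La$ is at most $e$. Hence
\begin{equation}\label{su}
1\le|P_{ij}|\le\|G_{ij}\|\le2|P_{ij}|,\qquad
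\log\|G_{ij}\|\le\int_0^T|\beta|\,dt\le J,\qquad e^{-1}\le\frac{|P_{0,j+1}|}{|P_{0j}|}\le e .
\end{equation}
For $\la\in\R$ define
\[
\gamma(\la)=\log|P_{0J}|,\qquad
\omega(\la)=\min_{0\le i\le j\le j'\le J}\frac{|P_{ij'}|}{|P_{ij}|\,|P_{jj'}|}\in(0,1].
\]
Thus $\gamma$ is the total expansion, and $\omega$ is small when an expansion is undone at a later time.

\begin{prop}\label{planch}
\begin{enumerate}
\item One has $\int_\R\gamma\,d\la=\pi\|\beta\|^2$ and $\int_{-2\kappa}^{2\kappa}\gamma\,d\la\ge\|\beta\|^2-CT\La^{-11}$.
\item For $0<\xi\le1/100$ one has $\Leb\{\omega\le\xi\}\le CJ^3\xi^{1/2}\|\beta\|^2$.
\item The function $\omega$ is Lipschitz with constant $CJ^2$, and $|\gamma'|\le CJ^2/\omega$.
\end{enumerate}
\end{prop}

\begin{proof}
1. For $\im\la\ge0$, let $\chi$ solve $\dot\chi=\ii\la\chi+\bar\beta-\beta\chi^2$ with $\chi(t_i)=0$. Since
\[
\frac d{dt}(1-|\chi|^2)=2|\chi|^2\im\la-2\re(\beta\chi)(1-|\chi|^2),
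\]
we have $|\chi|<1$ for $t\ge t_i$. The first column of $G(t_i,t)$ is $(1,e^{-\ii\la t}\chi)\exp\int_{t_i}^t\beta\chi$.
So $\log P_{ij}=\int_{t_i}^{t_j}\beta\chi\,dt$ is bounded and holomorphic in the upper half-plane, and continuous up to the real axis.
By the Poisson formula, for $y\ge1$,
\[
\frac1\pi\int_\R\frac{y^2}{y^2+\la^2}\log|P_{ij}|\,d\la=\re\int_{t_i}^{t_j}\beta\,y\chi\big|_{\la=\ii y}\,dt .
\]
At $\la=\ii y$ one has $\chi(t)=\int_{t_i}^te^{-y(t-t')}(\bar\beta-\beta\chi^2)(t')\,dt'$. Hence $|\chi|\le2\La/y$, and by \eqref{beta}
\[
|y\chi(t)-\bar\beta(t)|\le\La e^{-y(t-t_i)}+C\La^2y^{-1/5}+4\La^3y^{-2}.
\]
Therefore
\begin{equation}\label{poisson}
\frac1\pi\int_\R\frac{y^2}{y^2+\la^2}\log|P_{ij}|\,d\la=\int_{t_i}^{t_j}|\beta|^2dt+O(\La^4Ty^{-1/5}).
\end{equation}
Letting $y\to\infty$ gives $\int_\R\log|P_{ij}|\,d\la=\pi\int_{t_i}^{t_j}|\beta|^2dt$, and in particular the first assertion.
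For the second one take $y=\kappa$ in \eqref{poisson}: the region $|\la|\ge2\kappa$ contributes at most $\|\beta\|^2/5$ to the left-hand side.

2. Fix $i\le j\le j'$. The first row of $G(t,t_{j'})$ is proportional to $(1,e^{\ii\la t}\tilde\chi)$, where
$-\dot{\tilde\chi}=\ii\la\tilde\chi+\beta-\bar\beta\tilde\chi^2$ and $\tilde\chi(t_{j'})=0$.
This is the previous equation with time reversed and $\beta$ conjugated, so $\tilde\chi$ obeys the same bounds as $\chi$ for $t\le t_{j'}$.
Multiplying the row by the column gives
\[
\frac{P_{ij'}}{P_{ij}P_{jj'}}=1+\varphi,\qquad\varphi=\chi(t_j)\tilde\chi(t_j).
\]
In the closed upper half-plane $|\varphi|<1$, and $1+\varphi$ is bounded away from zero because the three logarithms are bounded.
Also $\varphi(\ii y)=O(y^{-2})$ as $y\to\infty$. On the real axis
$|\varphi|^2\le|\chi(t_j)|^2=1-|P_{ij}|^{-2}\le2\log|P_{ij}|$, so $\int_\R|\varphi|^2d\la\le2\pi\|\beta\|^2$.

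For $|\zeta|<1$ let $H(\zeta)=\re\big[(1+\zeta)^{-1/2}-1+\zeta/2\big]$. Then $H(\zeta)=O(|\zeta|^2)$ near the origin,
and $H(\zeta)\ge(2|1+\zeta|)^{-1/2}-3/2$ because $\re(1+\zeta)>0$. So $H(\zeta)+C|\zeta|^2$ is nonnegative for a suitable $C$,
and it is at least $\frac12\xi^{-1/2}$ when $|1+\zeta|\le\xi$.
The function $H\circ\varphi$ is bounded and harmonic, and $yH(\varphi(\ii y))\to0$.
The Poisson formula and monotone convergence give
\[
\tfrac12\xi^{-1/2}\Leb\{|1+\varphi|\le\xi\}\le\int_\R\big(H(\varphi)+C|\varphi|^2\big)d\la
=C\int_\R|\varphi|^2d\la\le2\pi C\|\beta\|^2 .
\]
It remains to sum over the triples $(i,j,j')$.

3. The $\la$-derivative of the matrix in \eqref{sys} has norm at most $T\La=J$. By Duhamel's formula and \eqref{su},
\[
|\partial_\la P_{ij'}|\le J\int_{t_i}^{t_{j'}}\|G(t,t_{j'})\|\,\|G(t_i,t)\|\,dt
\le CJ^2\max_{i\le j\le j'}|P_{ij}||P_{jj'}|\le\frac{CJ^2}{\omega}|P_{ij'}| .
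\]
So every $\log|P_{ij'}|$ has derivative bounded by $CJ^2/\omega$. The same holds almost everywhere
for the locally Lipschitz function $\log\omega$, whence $|\omega'|\le CJ^2$.
\end{proof}

\section{Differences of solutions: proof of Theorem \ref{main}, part 1}\label{part1}

We use twice that, for $0<\xi\le1$, the ball of radius $R$ in $\C^q$ can be partitioned into at most $(5R/\xi)^{2q}$
Borel sets of diameter at most $\xi$. To \emph{record} a vector with accuracy $\xi$ means to specify the set that contains it.

\subsection{Classes of solutions}

Record $(u_k(t))_{|k|\le L^6}$ with accuracy $L^{-3}$ at all times $t\in L^{-15}\Z\cap[0,T]$.
This partitions $\Omega$ into at most $e^K$ Borel sets, which we call \emph{classes}.
By the $H^s$ bound and item 2 of Lemma \ref{bounds}, two solutions in the same class satisfy $\|u-u'\|_0\le L^{-2}$ on $[0,T]$.

Let $\psi:\R^2\to[0,1]$ be smooth, even, supported in the unit disc and equal to $1$ on the disc of radius $1/2$,
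and let $\Pi=\psi(D/L)$. Then $\|v-\Pi v\|_{L^\infty}\le C\eta\|v\|_{C^\sigma}$ and $\|\Pi v\|_{L^\infty}\le CL\|v\|_0$.
So, within a class,
\begin{equation}\label{close}
\|u-u'\|_{L^\infty}\le C\eta\,(1+\|u\|_{C^\sigma}+\|u'\|_{C^\sigma}).
\end{equation}

\emph{Until the end of the proof of Proposition \ref{volume} we fix a class and a solution $u^*$ in it.}
Let $A_a(t)$ and $B_a(t)$ be the Fourier coefficients of $\Pi\sA(u^*)$ and $\Pi\sB(u^*)$, and set
\[
\phi(t)=\int_0^tA_0\,dt',\qquad\beta_a=-\ii B_ae^{2\ii\phi}.
\]
By Lemma \ref{bounds}, all the functions $A_a$ and $\beta_a$ satisfy \eqref{beta}.
To the special pair \eqref{pair} we attach the system \eqref{sys} with
\[
\beta=\beta_a,\qquad\la=\la_\nu:=\tfrac12\big(Q(a)+\nu^2Q(h_*)\big)=Q(k)+Q(k'),
\]
and the corresponding quantities $G_{ij},P_{ij},\gamma,\omega$. We call the pair \emph{irregular} if $\omega<1/\Gamma$.
If $\omega\ge1/\Gamma$, we call it \emph{unstable} when $\gamma\ge2$ and \emph{quiet} when $\gamma<2$.
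Let $m'$ and $m$ be the numbers of irregular and unstable pairs, and let $\Sigma$ be the sum of $\gamma$ over the unstable pairs.

\begin{prop}\label{count}
One has $m'\le CMJ^{-5/2}$, $\ m\le CM\La^2T^{5/6}$ and $\Sigma\ge MT/\kappa$.
\end{prop}

\begin{proof}
Fix $a$ and $h_*$, and let $\gamma_a$ and $\omega_a$ be the functions of Section \ref{dirac} for $\beta=\beta_a$.
The integers $\nu$ in \eqref{pair} all have the same parity. So the intervals $I_\nu$ with endpoints $\la_\nu$ and $\la_{\nu+2}$
have disjoint interiors. By \eqref{special},
\begin{equation}\label{length}
c\,\nu M^{-2}\le|I_\nu|\le CM^{-1}|2\la_\nu-Q(a)|^{1/2}\le CK^{1/2}M^{-1}.
\end{equation}
The lower bound implies that a set $E\subset\R$ contains at most $CM\Leb(E)^{1/2}$ of these intervals.
The upper bound and item 3 of Proposition \ref{planch} give two facts.
If the pair is irregular, then $\omega_a\le2/\Gamma$ on $I_\nu$.
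Otherwise $\omega_a\ge1/(2\Gamma)$, and hence $|\gamma_a-\gamma_a(\la_\nu)|\le1$, on $I_\nu$.

Thus the intervals of irregular pairs lie in $\{\omega_a\le2/\Gamma\}$, and those of unstable pairs lie in $\{\gamma_a\ge1\}$.
By Proposition \ref{planch}, the harmonic $a$ has at most $CMJ^{-7/2}\|\beta_a\|$ irregular pairs and at most $CM\|\beta_a\|$ unstable ones.
If $\|\beta_a\|\le T^{-1/2}$, then $\int|\beta_a|\,dt\le1$ and all its pairs are quiet, by \eqref{su}.
Lemma \ref{bounds} gives $\sum_a\langle a\rangle\|\beta_a\|^2\le\La^2T$, so
\[
\sum_{\|\beta_a\|>T^{-1/2}}\|\beta_a\|\le\sum_{|a|\le T^{2/3}}\|\beta_a\|+T^{1/2}\sum_{|a|>T^{2/3}}\|\beta_a\|^2\le C\La^2T^{5/6}.
\]
Since $\La^2T^{5/6}\le J$, this proves the bounds on $m'$ and $m$.

By item 3 of Lemma \ref{bounds}, $\sum_{|a|\le2\La^4}\|\beta_a\|^2\ge\frac12T\La^{-2}$.
So there is $a$ with $|a|\le2\La^4$ and $\|\beta_a\|^2\ge cT\La^{-10}$. For this harmonic $|Q(a)|\le\kappa$, and Proposition \ref{planch} gives
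\begin{equation}\label{mass}
\int_{-2\kappa}^{2\kappa}\gamma_a\,d\la\ge cT\La^{-10}.
\end{equation}
Choose two special vectors with opposite signs of $Q$, both congruent to $a$ modulo $2$ if $a\notin2\Z^2$.
Their intervals $I_\nu$ cover $[-2\kappa,2\kappa]$, apart from a gap of length $O(M^{-2})$ around $Q(a)/2$.
The gap and the intervals of irregular pairs have total length $O(J^{-5})$; since $\gamma_a\le J$, they contribute at most $1$ to \eqref{mass}.
The intervals of quiet pairs contribute at most $12\kappa$.
By \eqref{length}, each unstable pair contributes at most $C\kappa^{1/2}M^{-1}\gamma_a(\la_\nu)$.
Hence $\Sigma\ge cMT\La^{-10}\kappa^{-1/2}\ge MT/\kappa$.
\end{proof}

\subsection{Cells and the evolution over one step}

We now subdivide the class. With accuracy $\varrho$, record the vector of the exceptional modes at all times in $K^{-1}\Z\cap[0,T]$,
which include the $t_j$, and the vector of the modes of the irregular pairs at all times $t_j$.
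We call the resulting Borel sets \emph{cells}. By Proposition \ref{count}, their number is at most
\begin{equation}\label{cells}
\exp\big(5J\,[K^4(KT+1)+2m'(J+1)]\big)\le\exp(K^6+M).
\end{equation}

For a function $w(t,x)$ set $v_k=e^{\ii(Q(k)t+\phi)}w_k$. For each special pair set
$z_j=\big(v_k(t_j),\overline{v_{k'}(t_j)}\big)\in\C^2$.
For families indexed by pairs, $\|\cdot\|$ is the Euclidean norm. Let $w_{\mathcal N}$ be the projection of $w$ on the neutral modes.

\begin{lemma}\label{step}
Let $w=u'-u$, with $u$ and $u'$ in the same cell, and let $\Delta_j=\|w(t_j)\|_0$. For $0\le j<J$,
\begin{align}
\|z_{j+1}-G_{j,j+1}z_j\|&\le C\eta\Delta_j,\label{step1}\\
\|w_{\mathcal N}(t_{j+1})\|_0^2&\le\|w_{\mathcal N}(t_j)\|_0^2+C\eta\Delta_j^2+C\varrho\Delta_j.\label{step2}
\end{align}
\end{lemma}

\begin{proof}
Let $I=[t_j,t_{j+1}]$ and $g=g_u+g_{u'}+g_{u^*}$, so that $\int_Ig\,dt\le3$. We have
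\[
F(u')-F(u)=w\int_0^1\sA(u+\xi w)\,d\xi+\bar w\int_0^1\sB(u+\xi w)\,d\xi .
\]
The two coefficients are bounded by $Cg$. By \eqref{hyp} and \eqref{close}, they differ from $\Pi\sA(u^*)$ and $\Pi\sB(u^*)$
by at most $C\eta g$. Therefore
\begin{equation}\label{veq}
\dot v_k=\sum_{|b|\le L}\beta_be^{\ii(Q(k)+Q(b-k))t}\,\overline{v_{b-k}}
-\ii\sum_{0<|b|\le L}A_be^{\ii(Q(k)-Q(k-b))t}v_{k-b}-\ii V_kv_k+e_k ,
\end{equation}
with $\|e\|_0\le C\eta g\|v\|_0$ and $\|\dot v\|_0\le Cg\|v\|_0$. By Gronwall's lemma,
\begin{equation}\label{gron}
\sup_I\|v\|_0+\int_I\|\dot v\|_0\,dt\le C\Delta_j,\qquad\int_I\|e\|_0\,dt\le C\eta\Delta_j .
\end{equation}

Call a term in the two sums \emph{fast} if its frequency $\varpi$ satisfies $|\varpi|\ge K/4$.
If $y$ is one of the functions $A_b,\beta_b$, a shift by half a period and \eqref{beta} give
$|\int_{t_j}^tye^{\ii\varpi t'}dt'|\le C\La^2K^{-1/5}\le\eta L^{-2}$ for $t\in I$. Integrating by parts, we get
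\begin{equation}\label{osc}
\Big|\int_{t_j}^ty\,e^{\ii\varpi t'}\,Y\,dt'\Big|\le2\eta L^{-2}\Big(|Y(t_j)|+\int_I|\dot Y|\,dt'\Big)
\end{equation}
for every $C^1$ function $Y$. Note that $b$ takes $O(L^2)$ values.

Let $k$ be a special mode with harmonic $a$. By Lemma \ref{arith}, $|V_k|\le\eta$, and all the terms in the two sums are fast,
apart from the one containing $\beta_a$. Apply \eqref{osc} with $Y=\overline{v_{b-k}}$ or $Y=v_{k-b}$,
take the $\ell^2$ norm in $k$, sum over $b$, and use \eqref{gron}.
We find that the special pairs solve the integral form of \eqref{sys} on $I$, up to an error of total norm at most $C\eta\Delta_j$.
Since $\int_I|\beta_a|\,dt\le1$, Gronwall's lemma gives \eqref{step1}.

The far modes of $w$ have norm at most $2Re^{-K/2}\le\varrho$. The exceptional modes have norm at most $\varrho$ at the recorded times.
Between two such times $v$ moves by at most $C(\La/K)^\sigma\Delta_j$, by item 1 of Lemma \ref{bounds}.
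So the far and exceptional modes together have norm at most $2\varrho+C\eta\Delta_j$ on the whole of $I$.

Now insert \eqref{veq} in $\frac d{dt}\|w_{\mathcal N}\|_0^2=2\re\sum_{k\text{ neutral}}\dot v_k\overline{v_k}$ and integrate over $I$.
The potential does not contribute. The terms of the second sum with $k-b$ neutral cancel, because $A_{-b}=\overline{A_b}$.
Those with $k-b$ far or exceptional contribute at most $C(\varrho+\eta\Delta_j)\Delta_j$,
because multiplication by $\Pi\sA(u^*)$ has norm at most $Cg$.
Those with $k-b$ special are fast by Lemma \ref{arith}, and so are all the terms of the first sum.
To these we apply \eqref{osc} with $Y=v_{k-b}\overline{v_k}$ or $Y=\overline{v_{b-k}v_k}$.
By Cauchy--Schwarz in $k$ and \eqref{gron}, they contribute at most $C\eta\Delta_j^2$, and so does $e$. This proves \eqref{step2}.
\end{proof}

\section{Measure estimates: proof of Theorem \ref{main}, part 2}\label{part2}

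Let $S$ be the set of the first modes $k$ of the unstable pairs, so that $S$ has $m$ elements.
A \emph{slice} is the set of the data in a given cell whose coefficients $W_k$, $k\notin S$, have given values.
We regard it as a subset of $\C^S$.

\subsection{The expanding coordinates}

For an unstable pair define
\[
e_j^+=\frac{G_{0j}(1,0)^{\rm T}}{|P_{0j}|},\qquad e_j^-=\frac{G_{jJ}^{-1}(0,1)^{\rm T}}{|P_{jJ}|}.
\]
Both vectors have length at most $\sqrt2$, and $|\det(e_j^+,e_j^-)|=|P_{0J}|/(|P_{0j}||P_{jJ}|)\ge1/\Gamma$.
So we can write $z_j=x_je_j^++y_je_j^-$, with $|x_j|,|y_j|\le2\Gamma|z_j|$.
For $i\le j$ the matrix $G_{ij}$ is diagonal in these bases. It multiplies
\begin{equation}\label{dich}
x\ \text{ by }\ \frac{|P_{0j}|}{|P_{0i}|}\ge\frac1\Gamma,\qquad\text{and}\qquad
y\ \text{ by }\ \frac{|P_{jJ}|}{|P_{iJ}|}\le\Gamma .
\end{equation}
Collecting all the unstable pairs we obtain vectors $x_j=x_j(w)$ and $y_j=y_j(w)$ in $\C^S$, which are real-linear in $w$.
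Let $D_j$ be the diagonal matrix with entries $|P_{0,j+1}|/|P_{0j}|\in[e^{-1},e]$. As maps of $\R^{2m}$, these matrices satisfy
\begin{equation}\label{det}
\prod_{j<J}\det D_j=e^{2\Sigma}.
\end{equation}

\begin{lemma}\label{graph}
Let $w=u'-u$, with $u$ and $u'$ in the same slice. Then $x_0=(w_k(0))_{k\in S}$ and
\[
\|x_{j+1}-D_jx_j\|\le J^{-2}\|x_j\|+\varrho,\qquad0\le j<J .
\]
\end{lemma}

\begin{proof}
At time $0$ only the modes in $S$ are present in $w$, and $e_0^+=(1,0)^{\rm T}$. This gives the formula for $x_0$, and $y_0=0$.
Fix $j$ and let $\Delta=\max_{i\le j}\Delta_i$. We bound each part of $w(t_i)$, for $i\le j$.
\begin{itemize}
\item The far modes, the exceptional modes and the irregular pairs have total norm at most $3\varrho$.
\item By \eqref{step2}, $\|w_{\mathcal N}(t_i)\|_0^2\le CJ(\eta\Delta^2+\varrho\Delta)$.
\item For a quiet pair and $i'\le i$, one has $|P_{i'i}|\le\Gamma|P_{0i}|\le\Gamma^2|P_{0J}|\le e^2\Gamma^2$.
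Iterating \eqref{step1} forward from time $0$, we find that the quiet pairs have norm at most $CJ\Gamma^2\eta\Delta$.
\item In the same way, \eqref{step1} and \eqref{dich} give $\|y_i\|\le CJ\Gamma^2\eta\Delta$.
\item Iterating \eqref{step1} backward from time $t_j$ and using \eqref{dich}, we get $\|x_i\|\le\Gamma\|x_j\|+CJ\Gamma^2\eta\Delta$.
\end{itemize}
Adding these bounds gives
\[
\Delta\le2\Gamma\|x_j\|+C\big(J\Gamma^2\eta+\sqrt{J\eta}\,\big)\Delta+C\sqrt{J\varrho\Delta}+3\varrho .
\]
By \eqref{scales} this implies $\Delta\le4\Gamma\|x_j\|+CJ\varrho$. Finally, by \eqref{step1},
\[
\|x_{j+1}-D_jx_j\|\le C\Gamma\eta\Delta\le C\Gamma^{-1}\|x_j\|+CJ\Gamma^{-2}\varrho\le J^{-2}\|x_j\|+\varrho .\qedhere
\]
\end{proof}

\subsection{Measure of the set of slowly growing solutions}

\begin{prop}\label{volume}
Every slice has Lebesgue measure at most $(12\Gamma R)^{2m}e^{-2\Sigma}$.
\end{prop}

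\begin{proof}
Let $X$ be a nonempty slice. For $u\in X$ we have $\|x_j(u)\|\le2\Gamma R$.
Fix $j<J$, and choose a maximal family of solutions in $X$ whose points $x_j(u)$ have mutual distances at least $J^2\varrho$.
By Lemma \ref{graph}, on this finite family $x_{j+1}(u)-D_jx_j(u)$ is a Lipschitz function of $x_j(u)$, with constant $2J^{-2}$.
By Kirszbraun's theorem it extends to a map $E_j:\C^S\to\C^S$ with the same constant.
Put $\Phi_j=D_j+E_j$. By maximality and Lemma \ref{graph},
\[
\|x_{j+1}(u)-\Phi_j(x_j(u))\|\le4\varrho\qquad\text{for all }u\in X .
\]
Each $\Phi_j$ has Lipschitz constant at most $3$. So $\Phi=\Phi_{J-1}\circ\dots\circ\Phi_0$ satisfies
$\|\Phi(x_0(u))-x_J(u)\|\le2\cdot3^J\varrho\le1$. Thus $\Phi$ maps $x_0(X)$ into the ball of radius $3\Gamma R$,
whose volume is at most $(6\Gamma R)^{2m}$.

On the other hand $\Phi_j=D_j({\rm Id}+D_j^{-1}E_j)$, and the second factor is a bijection
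whose inverse has Lipschitz constant at most $(1-6J^{-2})^{-1}$.
By \eqref{det}, the map $\Phi^{-1}$ multiplies volumes by at most $(1-6J^{-2})^{-2mJ}e^{-2\Sigma}\le2^{2m}e^{-2\Sigma}$.
This concludes the proof, since $x_0(X)$ is a translate of $X$ by Lemma \ref{graph}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The modes in $S$ satisfy $|k|\le N^{\tau+6}$, and $\La$ is comparable to a positive power of $N$ depending only on $s,n,r$.
So we can choose $\theta=\theta(s,n,r,\tau)$ such that, if $\mu$ is of class $\theta$ and $N$ is large,
each $W_k$ with $k\in S$ has density at most $e^\La$.
By independence, Fubini's theorem and Propositions \ref{count} and \ref{volume}, each cell has $\mu$-measure at most
\[
e^{\La m}(12\Gamma R)^{2m}e^{-2\Sigma}\le\exp\big(CM\La^3T^{5/6}-2MT/\kappa\big)\le e^{-MT/\kappa}\le e^{-3M};
\]
here we used that $T^{5/6}=T/\kappa^2$. By \eqref{cells}, all the classes together contain at most $\exp(K+K^6+M)\le e^{2M}$ cells.
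This proves \eqref{goal}, and hence \eqref{quant}.

Suppose that $W\ne0$ and that \eqref{growth} fails. Then $T_*=\infty$ by the last assertion of Lemma \ref{bounds},
and $W$ belongs to the set in \eqref{quant} for all large $T$. Such data form a set of measure zero.
\end{proof}

\section{Prevalence and size of the set of aspect ratios}\label{last}

\begin{proof}[Proof of Corollary \ref{prev}]
For rational $s\in(s_n,1)$ and $R\in\mathbb N$, consider the set of smooth data such that $\|u(t)\|_s\le R(1+t)^\delta$
for all $t<T_*$, with $\delta$ as in Theorem \ref{main}. It is closed, by continuity of the flow.
Let $\mu$ make the $W_k$ independent and uniform in the discs of radii $e^{-\log^2\langle k\rangle}$.
This measure has compact support in $C^\infty$, and all its translates are of class $\theta$ for every $\theta$.
By Theorem \ref{main} all translates of our set are $\mu$-null; in particular the set has empty interior.
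The complement of the union of these countably many sets has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition \ref{size}]
For given $l$ and $N$, the conditions of Definition \ref{adm} involve finitely many partial quotients,
so they define a relatively open set of irrationals. Any finite word can be continued so as to meet them with $\tau=2$ and $N$ arbitrarily large:
append ones until $q_l$ is large, choose an odd $N\in[q_l^{1/2},q_l]$, append $N$ six times, and then append ones again.
So the admissible numbers are residual.

Let $Z_D$ be the set of irrationals in $(0,1)$ with partial quotients at most $D$.
Its Hausdorff dimension tends to $1$ as $D\to\infty$ \cite{Jar}. Fix $D$ and a small $\xi>0$.
Choose large integers $l_i$ and odd integers $N_i\in[e^{\xi l_i},2e^{\xi l_i}]$ with $\xi l_{i+1}\ge N_i$.
For $x\in Z_D$, obtain $\al(x)$ by inserting in the expansion of $x$ six partial quotients equal to $N_i$
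at the positions $l_i+1,\dots,l_i+6$, for every $i$.
Since $2^{(l-1)/2}\le q_l\le\prod_{1\le j\le l}(d_j+1)$, the number $\al(x)$ is admissible, with $\tau$ depending on $D$ and $\xi$.

Suppose that the expansions of $\al(x)$ and $\al(x')$ first differ at a large position $l+1$.
Let $\tilde q$ be the denominator of their common initial word with the inserted quotients removed,
and let $U=\prod_{l_i\le l+1}(N_i+2)^6\le e^{7\xi l}$.
Then $\tilde q\ge2^{l/3}$ and $|x-x'|\le\tilde q^{\,-2}$. Also $q_l\le U\tilde q$,
because inserting a partial quotient $d$ multiplies a denominator by at most $d+2$.
The two complete quotients at position $l+1$ are at most $D+1$, and they differ by at least $1/((D+1)U)$. Hence
\[
|\al(x)-\al(x')|\ge c_D\,U^{-1}q_l^{-2}\ge c_D\,\tilde q^{\,-2-100\xi}\ge c_D\,|x-x'|^{1+50\xi}.
\]
So the admissible numbers have dimension at least $\dim Z_D/(1+50\xi)$. Let $\xi\to0$ and $D\to\infty$.
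\end{proof}

\end{document}
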